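\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,enumitem,tikz,cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newenvironment{clproof}{\begin{list}{}{\setlength{\leftmargin}{3mm}}\item {\it Proof of Claim.} }{\hfill$\lozenge$\end{list}}

\begin{document}
\title{A polynomial-time algorithm for shortest paths and cycles\\ of prescribed length modulo $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every fixed positive integer $q$, a minimum-weight $(s,t)$-path whose number of edges has a prescribed residue modulo $q$ can be found in deterministic polynomial time in undirected graphs with nonnegative edge weights. The same holds for cycles.
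More generally, the algorithm handles any fixed number of constraints, each forbidding one value for a sum of edge labels in an abelian group.
As a consequence, shortest simple path queries on undirected graphs are tractable for every commutative regular language.
\end{abstract}

\section{Introduction}

The \emph{length} of a path or a cycle is its number of edges.
For a positive integer $q$, the \emph{shortest modular path problem} takes an undirected graph $G$ with nonnegative edge weights, two vertices $s$ and $t$, and an integer $p$. It asks for an $(s,t)$-path of minimum weight among those whose length is congruent to $p$ modulo $q$.
The difficulty is that a path may not repeat a vertex; for walks, one shortest path computation on $q$ copies of $V(G)$ suffices.
The case $q=2$ reduces to weighted matching~\cite{GP,LP}. Faster algorithms were given by Derigs~\cite{Derigs} for paths and by Yuster and Zwick~\cite{YZ} for even cycles in unweighted graphs.
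Amarilli~\cite{Amarilli} surveys these problems, including their directed versions, where it is NP-hard to decide whether such a path exists for every $q\ge2$.

For $q\ge3$, even the existence problem in undirected graphs was open for a long time.
Thomassen~\cite{Thomassen} solved it for cycles of length divisible by $q$.
In 1991, Arkin, Papadimitriou, and Yannakakis~\cite{APY} showed how to test whether \emph{all} $(s,t)$-paths have a given residue, and left open how to test whether \emph{some} path does.
Martens and Popp~\cite{MP} raised the question again in the context of graph databases.
It was answered in 2025 by Liu and Yoo~\cite{LY}, whose algorithm also handles a fixed number of disjoint paths.
These results do not find a shortest solution.
On the optimization side, Amarilli, Groz, and Wein~\cite{AGW} showed how to find a \emph{walk} of a given residue with the fewest distinct edges.

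A separate line of work concerns \emph{gain graphs}, in which an edge contributes a group element when traversed in one direction and its inverse when traversed in the other~\cite{Huynh,IY,KKY}.
An edge adds $1$ to the length of a path in both directions. Thus, gains describe the length modulo $2$, but not the length modulo $q$ for $q\ge3$; see~\cite{Amarilli,Huynh} for a comparison of the two models.

We settle the complexity of the shortest modular path problem for every fixed modulus.
To our knowledge, no polynomial-time algorithm has been published for any $q\ge3$, even for unit weights.

\begin{theorem}\label{thm:main}
For every positive integer $q$, there is a deterministic polynomial-time algorithm that, given a graph $G$ with nonnegative integer edge weights, distinct vertices $s$ and $t$, and an integer $p$, finds an $(s,t)$-path of minimum weight among those of length congruent to $p$ modulo $q$, or reports that there is none.
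The same holds for cycles in place of $(s,t)$-paths.
\end{theorem}

The weights are encoded in binary.
We obtain Theorem~\ref{thm:main} from the following statement, which is the minimum-weight version of the theorem of Liu and Yoo for one path.
For a labelling $\gamma$ of the edges by elements of an abelian group, let $\gamma(P)$ be the sum of the labels of the edges of $P$.

\begin{theorem}\label{thm:main2}
For every positive integer $r$, there is a deterministic polynomial-time algorithm for the following problem.
Given a graph $G$ with nonnegative integer edge weights, distinct vertices $s$ and $t$, and, for each $i\in\{1,\ldots,r\}$, an abelian group $\Gamma_i$, a labelling $\gamma_i\colon E(G)\to\Gamma_i$, and an element $g_i\in\Gamma_i$, find a minimum-weight $(s,t)$-path $P$ with $\gamma_i(P)\ne g_i$ for all $i$, or report that there is none.
\end{theorem}

The groups may be infinite, and an addition or an equality test in a group counts as one step.
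For example, labelling the edges at a vertex $v$ by $1\in\mathbb Z$, labelling all other edges by $0$, and forbidding the sum $0$ forces the path to visit $v$.
As an application, we show that for every commutative regular language, one can find a shortest path spelling a word of the language in an edge-labelled undirected graph in polynomial time (Corollary~\ref{cor:regular}).

The closest work in method is the recent algorithm of Zhao and Xiao~\cite{ZX} for a fixed number of disjoint paths of minimum total weight.
They keep cheapest partial solutions for a polynomial family of regions defined by distances. A dynamic program over regions also appears in the work of Lochet, Ramanujan, and Saurabh~\cite{LRS} on directed disjoint shortest paths.
Our algorithm has the same general form.
Zhao and Xiao control their regions by means of the vital linkage theorem~\cite{RS21}, which provides a rerouting but says nothing about its length modulo $q$.
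We instead prove a rerouting statement that respects the labels, and we define the regions by dual solutions of minimum-cost flow problems.
The proof uses neither the structure theory of graph minors nor the theorem of Liu and Yoo. In particular, it gives a short solution to the existence problem of Arkin, Papadimitriou, and Yannakakis.

The exponent of our running time involves Ramsey numbers, and we have not tried to reduce it.
It remains open whether Theorem~\ref{thm:main} extends to several disjoint paths with prescribed endpoints and a prescribed residue for each path.

\paragraph*{Sketch of the proof.}
Call a path \emph{feasible} if it satisfies the constraints, and let $P$ be the lightest feasible path, which we may assume to be unique.
If $P$ enters a vertex set $Y$ only a bounded number of times, then its part inside $Y$ is optimal for a subproblem with a bounded number of endpoints.
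Hence, we look for a polynomial family of vertex sets that cuts the unknown path $P$ down to single vertices, with few crossings at every step.

We first study the \emph{ears} of a feasible path, that is, the paths that meet it only in their endpoints.
Many ears bypassing disjoint subpaths can be combined into a second feasible path. The same is true of many ears that alternate between three subpaths; see Figure~\ref{fig:snake}.
It follows that if a subcubic tree of large pathwidth has all its leaves on a feasible path, then their union contains a second feasible path (Proposition~\ref{prop:tree}).

Next, we show that $P$ does not have many heavy subpaths that are pairwise joined by many disjoint light paths (Proposition~\ref{prop:heavy}).
Otherwise, the union of $P$ and the light paths contains a model of a large binary tree in which half of the branch sets are heavy.
Every feasible path in this union meets all the heavy branch sets, since it would otherwise be lighter than $P$.
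A feasible path with the fewest edges outside the tree then contradicts Proposition~\ref{prop:tree}.

By duality, the absence of many disjoint light paths is certified by prices on the vertices, and the prices define cuts.
The cuts that we need are determined by a bounded number of vertices and a scale, so we can list them without knowing $P$.
At a suitable scale, we obtain a cut that crosses $P$ fewer times than the number of prescribed vertices of $P$ on either of its sides (Proposition~\ref{prop:cut}).
This keeps the subproblems bounded throughout the recursion.

\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes the notation.
Section~\ref{sec:ears} treats rerouting along ears, and Section~\ref{sec:heavy} applies it to the lightest feasible path.
Section~\ref{sec:prices} constructs the family of cuts.
Section~\ref{sec:algorithm} contains the algorithm, the proofs of the two theorems, and the application.

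\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple, and undirected unless stated otherwise, and \emph{disjoint} means vertex-disjoint.
Let $[n]=\{1,\ldots,n\}$.
A graph is \emph{subcubic} if its maximum degree is at most $3$, and it is a \emph{linear forest} if its components are paths.
Functions on edges or vertices are extended to sets and subgraphs by summation.

An \emph{$(A,B)$-path} is a path with one endpoint in $A$ and the other in $B$. Its internal vertices are unrestricted, and a single vertex of $A\cap B$ counts as such a path.
The vertices of an $(s,t)$-path $P$ are ordered from $s$ to $t$, and $uPv$ is the subpath between $u$ and $v$.
An \emph{ear} of $P$ is a path with at least one edge that has no edge of $P$ and meets $P$ exactly in its endpoints.
The \emph{span} of an ear with endpoints $u$ and $v$ is $uPv$.

A \emph{separation} of a graph $H$ is a pair $(A,B)$ with $A\cup B=V(H)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$.
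We write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B'\subseteq B$.
We use Menger's theorem in the following form. If $(A,B)\le(A',B')$, then either $H[A'\cap B]$ has $j$ disjoint $(A\cap B,A'\cap B')$-paths, or there is a separation $(A'',B'')$ of order less than $j$ with $(A,B)\le(A'',B'')\le(A',B')$.

A \emph{model} of a tree $T$ in $H$ consists of disjoint connected vertex sets, called \emph{branch sets}, one for each vertex of $T$, such that the branch sets of adjacent vertices are joined by an edge.
A \emph{path-decomposition} of $H$ is a sequence of vertex sets, called \emph{bags}, such that every edge has both endpoints in some bag and the bags containing any given vertex form a nonempty interval.
The \emph{pathwidth} of $H$ is the least $\omega$ for which $H$ has a path-decomposition with bags of size at most $\omega+1$.
Pathwidth does not increase under taking minors, and subdividing the edges of a multigraph increases it by at most $2$.

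\begin{lemma}\label{lem:treesize}
Let $T$ be a subcubic tree of pathwidth at most $\omega$ in which every path has at most $\ell$ vertices. Then $|V(T)|\le(2\ell+2)^\omega$.
\end{lemma}
\begin{proof}
We use induction on $\omega$. If $\omega=0$, then $T$ has one vertex.
Otherwise, take a path-decomposition with nonempty bags of size at most $\omega+1$, and a path of $T$ from the first bag to the last.
This path meets every bag, so its deletion leaves at most $\ell+2$ trees of pathwidth at most $\omega-1$.
Hence, $|V(T)|\le\ell+(\ell+2)(2\ell+2)^{\omega-1}\le(2\ell+2)^\omega$.
\end{proof}

From now on, we fix $r$ and an instance of the problem in Theorem~\ref{thm:main2}, with weight function $w$.
A \emph{constant} is a number that depends only on $r$.
We replace the weight of the $j$-th edge $e_j$ by $2^{|E(G)|}w(e_j)+2^{j-1}$.
An optimal path for the new weights is optimal for the old ones. Thus, we may assume that the weights are positive integers and that distinct edge sets have distinct weights.

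Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_r$ and $\gamma=(\gamma_1,\ldots,\gamma_r)$.
An element $x\in\Gamma$ is \emph{allowed} if $x_i\ne g_i$ for all $i\in[r]$, and an $(s,t)$-path $P$ is \emph{feasible} if $\gamma(P)$ is allowed.
By Ramsey's theorem, there is a constant $\rho$ such that every colouring of the edges of $K_\rho$ with $r$ colours has a monochromatic triangle.

\begin{lemma}\label{lem:sum}
If $x\in\Gamma$ is allowed and $\delta_1,\ldots,\delta_\rho\in\Gamma$, then $x+\sum_{j\in I}\delta_j$ is allowed for some nonempty set $I\subseteq[\rho]$.
\end{lemma}
\begin{proof}
Suppose not. For $1\le a<b\le\rho$, colour $ab$ by an index $i$ such that the $i$-th coordinate of $\delta_a+\cdots+\delta_{b-1}$ equals $g_i-x_i$.
A triangle of colour $i$ gives $(g_i-x_i)+(g_i-x_i)=g_i-x_i$. So $x_i=g_i$, a contradiction.
\end{proof}

\section{Ears and rerouting}\label{sec:ears}

Replacing the span of a single ear may destroy feasibility.
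The next proposition says that a tree of large pathwidth attached to a feasible path always provides enough ears to reroute it. The weights play no role in this section.

\begin{proposition}\label{prop:tree}
There is a constant $\omega$ with the following property.
Let $P$ be a feasible path, and let $F$ be a subcubic tree in $G$ whose leaves lie on $P$.
If $P$ is the only feasible path in $P\cup F$, then $F$ has pathwidth at most $\omega$.
\end{proposition}

Throughout the section, $P$ is a feasible path.
A family of ears \emph{reroutes} $P$ if its union with $P$ contains a feasible path other than $P$.

\subsection{Ears with disjoint spans}

Ahn, Jaffke, Kwon, de Lima, and Park~\cite[Section~3]{AJKLP} control the chords of a shortest path of prescribed parity by using two parity-changing chords at once.
We need the corresponding exchange for general labels.

\begin{lemma}\label{lem:series}
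Every family of $\rho$ disjoint ears with disjoint spans reroutes $P$.
\end{lemma}
\begin{proof}
For every nonempty subfamily, replacing the spans by the ears gives an $(s,t)$-path other than $P$.
Apply Lemma~\ref{lem:sum} with $x=\gamma(P)$, where $\delta_j$ is the label of the $j$-th ear minus the label of its span.
\end{proof}

\subsection{Ears on three subpaths}

A \emph{double ear} consists of an ear $Q$ with endpoints $a,b$ and an ear $R$ with endpoints $c,d$. The two ears may intersect.
Its \emph{base} is the subpath $J=bPc$, which may be a single vertex.
Double ears are \emph{disjoint} if their graphs $Q\cup R\cup J$ are disjoint.
For a sequence of double ears, we use the same letters with indices.

\begin{lemma}\label{lem:snake}
Consider $4\rho$ disjoint double ears such that each of the sequences $(a_i)$, $(J_i)$, and $(d_i)$ is increasing or decreasing along $P$.
Let $S$, $M$, and $U$ be the minimal subpaths of $P$ containing all $a_i$, all $J_i$, and all $d_i$, respectively.
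If $S$, $M$, and $U$ are disjoint, then these ears reroute $P$.
\end{lemma}

\begin{figure}[t]
\centering
\begin{tikzpicture}[x=1.1cm,y=0.9cm]
\foreach \y/\name in {2/S,1/M,0/U}{
  \draw[dotted,thick] (0,\y)--(9,\y);
  \node[left] at (0,\y) {$\name^-$};
  \node[right] at (9,\y) {$\name^+$};
}
\draw[very thick] (0,2)--(1,2)--(1,1)--(0,1);
\draw[very thick] (9,0)--(8,0)--(8,1)--(9,1);
\draw[very thick,blue] (0,0)--(3,0)--(3,1)--(2,1)--(2,2)--(5,2)--(5,1)--(4,1)--(4,0)--(7,0)--(7,1)--(6,1)--(6,2)--(9,2);
\end{tikzpicture}
\caption{Two moves of type $1$ in Lemma~\ref{lem:snake}. The vertical segments are ears, and the dotted segments are deleted. The pairing of the six ports does not depend on the number of moves.}
\label{fig:snake}
\end{figure}

\begin{proof}
Let $S^-=a_1$, $S^+=a_{4\rho}$, $U^-=d_1$, and $U^+=d_{4\rho}$. Let $M^-$ and $M^+$ be the endpoints of $M$ in $J_1$ and $J_{4\rho}$, respectively.
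We call these six distinct vertices \emph{ports}, and consider the pairings
\begin{align*}
\Pi_0&=\{S^-S^+,\ M^-M^+,\ U^-U^+\},\\
\Pi_1&=\{S^-M^-,\ M^+U^+,\ U^-S^+\},\\
\Pi_2&=\{U^-M^-,\ M^+S^+,\ S^-U^+\}.
\end{align*}

Let $i$ be odd. The \emph{$Q$-switch at $i$} deletes the edges and internal vertices of $a_iPa_{i+1}$ and $b_iPb_{i+1}$, and adds $Q_i$ and $Q_{i+1}$.
The \emph{$R$-switch at $i$} deletes the edges and internal vertices of $c_iPc_{i+1}$ and $d_iPd_{i+1}$, and adds $R_i$ and $R_{i+1}$.
Switches at distinct odd indices involve disjoint subgraphs.
For $j\in[\rho]$, the $j$-th \emph{move of type $1$} consists of the $Q$-switch at $4j-3$ and the $R$-switch at $4j-1$.
Moves of \emph{type $2$} are defined by exchanging $Q$ and $R$.

Any nonempty set of moves of type $1$ turns $S\cup M\cup U$ into three disjoint paths that pair the ports according to $\Pi_1$; see Figure~\ref{fig:snake}.
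Indeed, the first ear used joins $S^-$ to $M^-$, and the last ear used joins $M^+$ to $U^+$.
The third path starts at $U^-$.
At a chosen move $j$, it crosses from $U$ to $S$ along $R_{4j-1}$, $c_{4j-1}Pb_{4j-2}$, and $Q_{4j-2}$.
If $j'$ is the next chosen move, then it follows $S$ to $a_{4j'-3}$, returns to $U$ along $Q_{4j'-3}$, $b_{4j'-3}Pc_{4j}$, and $R_{4j}$, and follows $U$ to $d_{4j'-1}$.
After the last chosen move, it follows $S$ to $S^+$.
These three paths use all the added ears and all the remaining edges of $S\cup M\cup U$.
By symmetry, any nonempty set of moves of type $2$ gives the pairing $\Pi_2$.

Close $P$ into a cycle by a new edge between $s$ and $t$.
Deleting the edges and internal vertices of $S$, $M$, and $U$ from this cycle leaves three paths, which define a pairing $\Pi$ of the ports.
The union of two pairings of six points is a single cycle if and only if they have no common pair. In particular, $\Pi\cap\Pi_0=\emptyset$.

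Suppose that $\Pi$ shares a pair with each of $\Pi_1$ and $\Pi_2$.
These two pairs are disjoint, so they are $S^-M^-$ and $M^+S^+$, or $M^+U^+$ and $U^-M^-$, or $U^-S^+$ and $S^-U^+$.
In each case, the third pair of $\Pi$ belongs to $\Pi_0$, a contradiction.

Therefore, for one of the two types, every nonempty set of moves of that type gives a single cycle through the new edge, and hence an $(s,t)$-path other than $P$.
The $j$-th move changes the label by an element $\delta_j$ that does not depend on the other moves.
By Lemma~\ref{lem:sum}, one of these paths is feasible.
\end{proof}

\begin{lemma}\label{lem:double}
There is a constant $N$ with the following property.
Let $x\in V(P)$, and consider $N$ disjoint double ears such that every $a_i$ precedes $x$, and every $b_i$, $c_i$, and $d_i$ follows $x$.
Then these ears reroute $P$.
\end{lemma}
\begin{proof}
Index the double ears so that $(J_i)$ is increasing.
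Colour each pair $i<j$ by the relative orders on $P$ of $a_i$ and $a_j$, of $d_i$ and $d_j$, of $d_i$ and $J_j$, and of $d_j$ and $J_i$.
By disjointness, there are at most $16$ colours.
For $N$ large enough, Ramsey's theorem gives $4\rho+1$ double ears all of whose pairs have the same colour. We keep only these, and renumber them in order.

If $d_i$ follows $J_j$ for all $i<j$, then we discard the last double ear, and all remaining $d_i$ follow all remaining bases.
If $d_j$ precedes $J_i$ for all $i<j$, then we discard the first double ear, and all remaining $d_i$ precede all remaining bases.
In both cases, $(a_i)$ and $(d_i)$ are monotone, and $x$ separates the $a_i$ from the bases and the $d_i$ on $P$. So Lemma~\ref{lem:snake} applies.

Otherwise, for $1<i\le4\rho$, the span of $R_i$ lies strictly between $J_{i-1}$ and $J_{i+1}$.
Then Lemma~\ref{lem:series} applies to $R_2,R_4,\ldots,R_{2\rho}$.
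\end{proof}

\subsection{Proof of Proposition~\ref{prop:tree}}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Call two edges of $E(F)\setminus E(P)$ equivalent if some path of $F$ contains both of them and has no internal vertex on $P$.
The subgraphs formed by the equivalence classes are called \emph{bridges}, and their vertices on $P$ are called \emph{attachments}.
Since $F$ is a subcubic tree with all leaves on $P$, each bridge is a subcubic tree whose leaves are exactly its attachments.
Distinct bridges meet only in attachments, and every vertex lies in at most three bridges.
We may assume that there is a bridge, as otherwise $F$ is a path.
Let $\beta=2^{4\rho^2}$.

\begin{claim}\label{cl:attachments}
Every bridge has at most $\beta$ attachments.
\end{claim}
\begin{clproof}
A subcubic tree with more than $\beta$ leaves has a path between two leaves that contains $4\rho^2$ vertices of degree $3$.
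At each of these vertices, choose a leaf in the branch leaving the path.
By the Erd\H{o}s--Szekeres theorem, some $2\rho$ of the chosen leaves, listed in the order of their branches, are monotone along $P$.
Join the first to the second, the third to the fourth, and so on, within the bridge.
We obtain $\rho$ disjoint ears with disjoint spans, which contradicts Lemma~\ref{lem:series}.
\end{clproof}

Two attachments, of the same bridge or of different bridges, are \emph{close} if no attachment lies strictly between them on $P$. Each attachment is close to at most three attachments, including itself.
List the bridges as $B_1,\ldots,B_\nu$ so that their first attachments are nondecreasing along $P$.
For $i\in[\nu]$, let $X_i$ be the set of attachments of $B_1,\ldots,B_{i-1}$ that are close to an attachment of one of $B_i,\ldots,B_\nu$.

\begin{claim}\label{cl:boundary}
For every $i\in[\nu]$, we have $|X_i|<9\beta+18\beta^2N$.
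\end{claim}
\begin{clproof}
Suppose not, and let $x$ be the first attachment of $B_i$.
For each $u\in X_i$, choose a bridge $B(u)$ of index less than $i$ containing $u$, and a bridge $B'(u)$ of index at least $i$ with an attachment $v(u)$ close to $u$.
By Claim~\ref{cl:attachments}, each bridge is chosen for at most $3\beta$ vertices $u$, and it meets at most $3\beta$ bridges, including itself.

Discard the at most $9\beta$ vertices $u$ for which $B(u)\cup B'(u)$ contains $x$.
Each graph $B(u)\cup B'(u)$ meets $B(u')\cup B'(u')$ for at most $18\beta^2$ vertices $u'$, including $u$.
Thus, we can greedily select $N$ of the remaining vertices whose graphs $B(u)\cup B'(u)$ are disjoint.

Let $u$ be selected.
By the order of the bridges, the first attachment $a(u)$ of $B(u)$ precedes $x$, and all attachments of $B'(u)$ follow $x$.
Since $x$ is an attachment other than $u$, and $u$ is close to $v(u)$, the vertex $u$ also follows $x$.
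The path of $B(u)$ from $a(u)$ to $u$ and a path of $B'(u)$ from $v(u)$ to another attachment form a double ear with base $uPv(u)$.
The base has no attachments other than $u$ and $v(u)$, so these $N$ double ears are disjoint.
This contradicts Lemma~\ref{lem:double}.
\end{clproof}

The graph $P\cup F$ is a subdivision of a multigraph $H$ whose vertices are $s$, $t$, the attachments, and the vertices of degree $3$ in the bridges.
Let
\[
Y_i=X_i\cup\{s,t\}\cup\bigl(V(B_i)\cap V(H)\bigr).
\]
An attachment $u\notin\{s,t\}$ occurs in $Y_i$ exactly for the indices $i$ from the first bridge containing $u$ to the last bridge with an attachment close to $u$.
Every other vertex of $H$ occurs in one set $Y_i$ or in all of them.
An edge of $H$ coming from $B_i$ has both endpoints in $Y_i$.
Two close attachments both lie in $Y_j$, where $j$ is the least index such that $B_1\cup\cdots\cup B_j$ contains both.
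The remaining edges of $H$ are incident with $s$ or $t$.
Hence, $(Y_1,\ldots,Y_\nu)$ is a path-decomposition of $H$.

By the two claims, $|Y_i|\le11\beta+18\beta^2N+2$.
Therefore, the pathwidth of $P\cup F$, and hence that of $F$, is bounded by a constant.
\end{proof}

\section{Heavy subpaths}\label{sec:heavy}

In the remainder of the paper, $P$ denotes the lightest feasible path. Statements about $P$ are made under the assumption that a feasible path exists.
For $v\in V(P)\setminus\{t\}$, the \emph{mass} $\mu(v)$ is the weight of the edge from $v$ to its successor on $P$. All other vertices have mass $0$.
A subgraph avoiding a vertex set $D$ thus misses edges of $P$ of total weight at least $\mu(D)$.

\begin{proposition}\label{prop:heavy}
There is a constant $k\ge2$ with the following property.
Let $\Lambda>0$, and let $I_1,\ldots,I_k$ be disjoint subpaths of $P$, each of mass greater than $k^4\Lambda$.
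Then there are distinct $i,j\in[k]$ such that $G$ does not have $k$ disjoint $(V(I_i),V(I_j))$-paths, each of weight at most $\Lambda$.
\end{proposition}

We first find a tree model that is separated from many of the subpaths and linked to them.
The argument adapts Diestel's proof of the excluded forest theorem~\cite{Diestel}; see also Leaf and Seymour~\cite{LS}.

\begin{lemma}\label{lem:model}
Let $T$ be a tree with $h$ vertices, and let $H$ be a connected graph.
Let $I_1,\ldots,I_{2h}$ be disjoint connected subgraphs of $H$, every two of which are joined by $h+1$ disjoint paths, and let $z_i\in V(I_i)$ for each $i$.
Then, after renumbering these subgraphs, there is a separation $(A,B)$ of $H$ with $A\cap B=\{x_1,\ldots,x_h\}$ such that
\begin{enumerate}[label=(\arabic*)]
\item $H[A]$ has a model of $T$ in which every branch set contains exactly one vertex of $A\cap B$,
\item $V(I_i)\subseteq B\setminus A$ for every $i\in[h]$, and
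\item $H[B]$ has disjoint paths $Q_1,\ldots,Q_h$, where $Q_i$ joins $x_i$ to $z_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a separation $(A,B)$ \emph{small} if its order is at most $h$ and some $I_i$ lies in $B\setminus A$.
In this case, every $I_j$ avoiding $A\cap B$ lies in $B\setminus A$, because it is joined to $I_i$ by a path avoiding $A\cap B$.
A small separation $(A,B)$ is \emph{tight} if every other small separation $(A',B')\ge(A,B)$ has larger order.

Choose subtrees $T_1\subseteq\cdots\subseteq T_h=T$ with $|V(T_j)|=j$, and let $T_0$ be empty.
For $j=0,\ldots,h$, we construct a tight separation $(A,B)$ of order $j$ that satisfies (1) with $T_j$ in place of $T$.
For $j=0$, we take $(\emptyset,V(H))$, which is tight because $H$ is connected.

Suppose that $(A,B)$ has been constructed for some $j<h$.
If $j=0$, then let $v$ be any vertex.
Otherwise, let $x\in A\cap B$ lie in the branch set of the neighbour of the new vertex of $T_{j+1}$, and let $v$ be a neighbour of $x$ in $B\setminus A$.
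Such a neighbour exists, since otherwise $(A,B\setminus\{x\})$ would contradict tightness.
We add the branch set $\{v\}$.
The separation $(A\cup\{v\},B)$ has order $j+1$, and it is small because some $I_i$ avoids $(A\cap B)\cup\{v\}$.

Let $(A',B')\ge(A\cup\{v\},B)$ be maximal among the small separations of order at most $j+1$.
Every separation between these two is small and differs from $(A,B)$, so its order is at least $j+1$.
Thus, $(A',B')$ is tight of order $j+1$, and Menger's theorem gives $j+1$ disjoint paths in $H[A'\cap B]$ from $(A\cap B)\cup\{v\}$ to $A'\cap B'$.
Extending the branch sets along these paths completes the step.

Now let $(A,B)$ be the separation for $j=h$.
At least $h$ of the subgraphs $I_i$ lie in $B\setminus A$. Let $Z$ be the set of their vertices $z_i$.
Suppose that $H[B]$ does not have $h$ disjoint $(A\cap B,Z)$-paths.
Then there is a separation $(A',B')$ of order less than $h$ with $(A,B)\le(A',B')\le(V(H),Z)$.
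Some $I_i$ with $z_i\in Z$ avoids $A'\cap B'$, and hence lies in $B'\setminus A'$.
So $(A',B')$ is small, which contradicts tightness.
This gives (2) and (3).
\end{proof}

The paths $Q_i$ may cross the subgraphs $I_j$ many times, so we cannot simply add $Q_i\cup I_i$ to a branch set.
The next lemma distributes the mass by shortening these paths.

\begin{lemma}\label{lem:spread}
Let $\delta>0$. Let $Q_1,\ldots,Q_h$ be disjoint paths in $G$, where $Q_i$ joins $x_i$ to $z_i$.
Let $I_1,\ldots,I_h$ be disjoint paths in $G$ such that $z_i$ is an endpoint of $I_i$ and $\mu(I_i)>2h\delta$.
Then $\bigcup_{i\in[h]}(Q_i\cup I_i)$ has disjoint connected vertex sets $D_1,\ldots,D_h$ with $x_i\in D_i$, at least $h/2$ of which have mass greater than $\delta$.
\end{lemma}
\begin{proof}
Consider a choice of subpaths $Q_i'$ of $Q_i$ starting at $x_i$, and let $W=\bigcup_iV(Q_i')$.
The \emph{tail} of a vertex $u\in W\cap V(I_j)$ is the maximal subpath of $I_j$ that starts at $u$, leads away from $z_j$, and contains no other vertex of $W$.
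The tail of any other vertex of $W$ is the vertex itself.
The tails are disjoint.
Let $D_i$ be the union of the vertex sets of the tails of the vertices of $Q_i'$. These sets are disjoint and connected.

Call $i$ \emph{heavy} if $\mu(D_i)>\delta$, and \emph{full} if $Q_i'=Q_i$.
Among the choices in which every index is heavy or full, take one with $|W|$ minimum.
Deleting the last vertex of $Q_i'$ does not shrink the tail of any other vertex.
By minimality, the tails of the vertices of $Q_i'$ other than its last vertex therefore have total mass at most $\delta$.

Let $j$ be full. Then $z_j\in W$, so the tails in $I_j$ partition $V(I_j)$.
Those that do not belong to last vertices have total mass at most $h\delta$, and there are at most $h$ others.
Hence, one of the others has mass greater than $\delta$. That is, $I_j$ contains the last vertex of $Q_i'$ for some heavy index $i$.
Since the paths $I_j$ are disjoint, there are at least as many heavy indices as full indices.
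As every index is heavy or full, at least $h/2$ indices are heavy.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:heavy}]
Let $\omega$ be given by Proposition~\ref{prop:tree}, and choose $d$ with $2^d>(4d+4)^\omega$.
Let $T$ be the complete binary tree with $h=2^{d+1}-1$ vertices, and let $k=2h$.

Suppose that every two of $I_1,\ldots,I_k$ are joined by $k$ disjoint paths of weight at most $\Lambda$.
Let $H$ be the union of $P$ and all these paths, and let $\delta=k^3\Lambda$.
Then $H$ is connected, $w(E(H)\setminus E(P))\le\delta$, and $\mu(I_i)>2h\delta$ for all $i$.
A path in $H$ that avoids a set $D$ has weight at most $w(P)-\mu(D)+\delta$.
Therefore,
\begin{equation}\label{eq:meets}
\text{every feasible path in $H$ meets every vertex set of mass greater than $\delta$.}
\end{equation}

Apply Lemma~\ref{lem:model} with $z_i$ an endpoint of $I_i$, and then apply Lemma~\ref{lem:spread}.
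Each resulting set $D_i$ meets $A$ only in $x_i$.
Adding $D_i$ to the branch set containing $x_i$ gives a model of $T$ in $H$ in which at least $2^d$ branch sets have mass greater than $\delta$.
Let $F$ be a tree consisting of a spanning tree of each branch set and one connecting edge for each edge of $T$.

Choose a feasible path $P'$ in $H$ with $|E(P')\setminus E(F)|$ minimum.
If $P''$ is a feasible path in $P'\cup F$, then $P''$ contains all of $E(P')\setminus E(F)$ by this choice.
So the symmetric difference of $E(P')$ and $E(P'')$ is a subgraph of $F$ in which all degrees are even, and it is therefore empty.
Thus, $P'$ is the only feasible path in $P'\cup F$.

Let $T'$ be the minimal subtree of $T$ containing the vertices whose branch sets have mass greater than $\delta$.
By~\eqref{eq:meets}, we can choose a vertex of $P'$ in the branch set of each leaf of $T'$.
Since $T'$ is subcubic, the minimal subtree of $F$ containing the chosen vertices is a subdivision of $T'$, and its leaves lie on $P'$.
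By Proposition~\ref{prop:tree}, $T'$ has pathwidth at most $\omega$.
Every path of $T'$ has at most $2d+1$ vertices, so Lemma~\ref{lem:treesize} gives $2^d\le|V(T')|\le(4d+4)^\omega$, a contradiction.
\end{proof}

\section{Prices and balanced cuts}\label{sec:prices}

For $R\subseteq V(G)$, let $\partial R$ be the set of edges \emph{of $P$} with exactly one endpoint in $R$.
With $k$ as in Proposition~\ref{prop:heavy}, define the constants
\[
K=20k^5,\qquad m=6K,\qquad\tau=(k+1)m.
\]
The goal of this section is the following proposition. The family in it is computed without knowing $P$.

\begin{proposition}\label{prop:cut}
One can compute in polynomial time a family $\mathcal R$ of subsets of $V(G)$ with the following property.
For every $T\subseteq V(P)$ with $|T|=\tau$, there is $R\in\mathcal R$ such that
\[
|\partial R|\le2K,\qquad|T\cap R|>2K,\qquad\text{and}\qquad|T\setminus R|>2K.
\]
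\end{proposition}

\subsection{Price functions}

Let $\Lambda$ be a positive integer. A \emph{price function} is a map $y\colon V(G)\to\mathbb R_{\ge0}$.
The \emph{cost} of a path $Q$ with respect to $\Lambda$ and $y$ is $w(Q)/\Lambda+y(V(Q))$.
We say that $y$ \emph{blocks $A$ from $B$ at $\Lambda$} if every $(A,B)$-path has cost at least $1$.
Let $\kappa_\Lambda(A,B)$ be the minimum of $y(V(G))$ over all such $y$.
This quantity is nondecreasing in each of $A$, $B$, and $\Lambda$. Adding price functions shows that
\begin{equation}\label{eq:subadditive}
\kappa_\Lambda(A\cap A',B\cup B')\le\kappa_\Lambda(A,B)+\kappa_\Lambda(A',B').
\end{equation}

Given $A$, $\Lambda$, and $y$, the \emph{potential} $\pi(v)$ is the minimum of $1$ and the costs of all $(A,\{v\})$-paths. It satisfies
\begin{equation}\label{eq:potential}
\pi(a)\le y(a)\quad\text{for }a\in A,\qquad
\pi(v)\le\pi(u)+w(uv)/\Lambda+y(v)\quad\text{for adjacent }u,v.
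\end{equation}
Moreover, $y$ blocks $A$ from $B$ if and only if some function $\pi$ satisfies~\eqref{eq:potential} and is at least $1$ on $B$.
Thus, $\kappa_\Lambda(A,B)$ and a price function attaining it can be computed in polynomial time by linear programming.

We use two standard facts on minimum-cost circulations; see~\cite[Chapter~12]{Schrijver}.
With integer capacities, there is an integral optimal circulation. Also, a circulation is optimal if and only if its residual network has no directed cycle of negative cost.

\begin{lemma}\label{lem:flow}
Let $A,B\subseteq V(G)$.
\begin{enumerate}[label=(\arabic*)]
\item $\kappa_\Lambda(A,B)$ is the maximum of $\sum_{Q\in\mathcal Q}(1-w(Q)/\Lambda)$ over all families $\mathcal Q$ of disjoint $(A,B)$-paths.
\item There is $B_0\subseteq B$ with $|B_0|\le|A|$ such that the set
\[
\overline{B_0}=\{v\in V(G):\kappa_\Lambda(A,B_0\cup\{v\})=\kappa_\Lambda(A,B_0)\}
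\]
contains $B$ and satisfies $\kappa_\Lambda(A,\overline{B_0})=\kappa_\Lambda(A,B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Form a network as follows.
Replace each vertex $v$ by an arc $v^-v^+$ of capacity $1$, and each edge $uv$ by arcs $u^+v^-$ and $v^+u^-$ of cost $w(uv)/\Lambda$.
Add a source with an arc to $a^-$ for each $a\in A$, a sink with an arc from $b^+$ for each $b\in B$, and an arc of cost $-1$ from the sink to the source.
All other costs are $0$, and all other capacities are $|V(G)|$.

By linear programming duality, $\kappa_\Lambda(A,B)$ is the maximum value of a fractional packing of $(A,B)$-paths with vertex capacities $1$, where a path $Q$ has value $1-w(Q)/\Lambda$.
This maximum is the negative of the minimum cost of a circulation in the network. An integral optimal circulation gives a family $\mathcal Q$ attaining it.

(2) Let $\mathcal Q$ attain the maximum in (1), and let $B_0$ consist of the last vertices of its paths, traversed from $A$ to $B$.
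Then $|B_0|\le|A|$ and $\kappa_\Lambda(A,B_0)=\kappa_\Lambda(A,B)$. By monotonicity, $B\subseteq\overline{B_0}$.

Suppose that the circulation given by $\mathcal Q$ is not optimal in the network for $(A,\overline{B_0})$.
Then its residual network has a negative directed cycle.
This cycle enters the sink at most once, so it lies in the residual network for $(A,B_0\cup\{v\})$ for some $v\in\overline{B_0}$.
Hence, $\kappa_\Lambda(A,B_0\cup\{v\})>\kappa_\Lambda(A,B_0)$, a contradiction.
\end{proof}

A \emph{scale} is one of the numbers $1,2,4,\ldots,2^L$, where $L$ is the least nonnegative integer with $2^L\ge w(E(G))$.
For each scale $\Lambda$ and all sets $A,B_0\subseteq V(G)$ of size at most $\tau$, compute $\overline{B_0}$, one price function attaining $\kappa_\Lambda(A,\overline{B_0})$, and its potential $\pi$.
Let $\mathcal R_0$ consist of the sets $\{v:\pi(v)<\lambda\}$ for all these potentials and all $\lambda\in(0,1]$.
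Each potential gives at most $|V(G)|+1$ sets, so $\mathcal R_0$ can be computed in polynomial time.

For $U\subseteq V(P)$, let $E_U$ be the set of edges of $P$ with an endpoint in $U$, and let
\[
w_\Lambda(U)=\sum_{e\in E_U}\min\{1,w(e)/\Lambda\}.
\]

\begin{lemma}\label{lem:level}
Let $\Lambda$ be a scale, let $A,B\subseteq V(G)$ with $|A|\le\tau$, and let $U\subseteq V(P)$.
Then there is $R\in\mathcal R_0$ with $R\cap B=\emptyset$ and
\[
|A\setminus R|+|E_U\cap\partial R|\le3\kappa_\Lambda(A,B)+w_\Lambda(U).
\]
\end{lemma}
\begin{proof}
By (2) of Lemma~\ref{lem:flow}, one of the price functions $y$ computed for $A$ and $\Lambda$ blocks $A$ from $B$ and has total price $\kappa_\Lambda(A,B)$.
Let $\pi$ be its potential, choose $\lambda\in(0,1]$ uniformly at random, and let $R=\{v:\pi(v)<\lambda\}$.
Since $\pi=1$ on $B$, we have $R\cap B=\emptyset$.

By~\eqref{eq:potential}, a vertex $a\in A$ lies outside $R$ with probability $\pi(a)\le y(a)$, and an edge $uv$ of $P$ lies in $\partial R$ with probability
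\[
|\pi(u)-\pi(v)|\le\min\{1,w(uv)/\Lambda\}+y(u)+y(v).
\]
Each vertex is incident with at most two edges of $P$. So the required inequality holds in expectation, and hence for some $\lambda$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cut}}

Fix $T\subseteq V(P)$ with $|T|=\tau$, and let $\Lambda$ be a scale.
\begin{itemize}
\item $T$ is \emph{breakable at $\Lambda$} if there are $A,B\subseteq T$ with $|A|,|B|\ge m$ and $\kappa_\Lambda(A,B)\le3k$.
\item $T$ is \emph{enclosed at $\Lambda$} if there are $A\subseteq T$ and $U\subseteq V(P)$ with
\[
|T\setminus A|\le km,\qquad w_\Lambda(U)\le5k^5,\qquad\text{and}\qquad\kappa_\Lambda(A,V(P)\setminus U)\le3k^2.
\]
\end{itemize}
The first property gives a cut that splits $T$, but this cut may cross $P$ many times.
The second property allows us to ignore the crossings outside a light part of $P$.

\begin{lemma}\label{lem:dichotomy}
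At every scale $\Lambda$, the set $T$ is breakable or enclosed.
\end{lemma}
\begin{proof}
Starting from $s$, repeatedly remove the shortest initial subpath of mass greater than $3k^4\Lambda$.
We call the removed subpaths \emph{chunks}, and the final subpath, of mass at most $3k^4\Lambda$, the \emph{remainder}.
If $U$ is the vertex set of a chunk or of the remainder, then all but at most two edges of $E_U$ have total weight at most $3k^4\Lambda$. So $w_\Lambda(U)\le3k^4+2\le5k^4$.

Call $Y\subseteq V(P)$ \emph{loose} if $\kappa_\Lambda(A,Y)\le3k$ for some $A\subseteq T$ with $|T\setminus A|\le m$. The empty set is loose.
Scan the chunks in order and collect them into groups, closing the current group as soon as its vertex set is not loose.

Suppose first that fewer than $k$ groups are closed.
Let $U$ consist of the vertices of the remainder and of the last chunk of each closed group.
Then $w_\Lambda(U)\le5k^5$, and $V(P)\setminus U$ is a union of at most $k$ loose sets.
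By~\eqref{eq:subadditive}, $T$ is enclosed at $\Lambda$.

Suppose now that at least $k$ groups are closed.
They induce disjoint subpaths of mass greater than $k^4\cdot3\Lambda$.
By Proposition~\ref{prop:heavy}, two of them, with vertex sets $Y$ and $Y'$, are not joined by $k$ disjoint paths of weight at most $3\Lambda$.
By (1) of Lemma~\ref{lem:flow}, $\kappa_{3\Lambda}(Y,Y')\le k$.
Multiplying the prices by $3$, we obtain $y$ with $y(V(G))\le3k$ such that every $(Y,Y')$-path has cost at least $3$ with respect to $\Lambda$ and $y$.

Let $A$ be the set of vertices of $T$ joined to $Y$ by a path of cost less than $1$, and define $B$ in the same way for $Y'$.
Then $y$ blocks $T\setminus A$ from $Y$ at $\Lambda$. As $Y$ is not loose, $|A|>m$. Similarly, $|B|>m$.
If some $(A,B)$-path had cost less than $1$, then its union with two paths of cost less than $1$ would contain a $(Y,Y')$-path of cost less than $3$.
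Thus, $y$ blocks $A$ from $B$, and $T$ is breakable at $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Let $\mathcal R=\{R_1\cap R_2:R_1,R_2\in\mathcal R_0\}$, and let $T$ be as above.

As all weights are at least $1$, we have $\kappa_1(A,B)=0$ for disjoint $A$ and $B$. So $T$ is breakable at scale $1$.
Also, $T$ is enclosed at scale $2^L$, with $A=T$ and $U=V(P)$.
Let $\Lambda$ be the largest scale at which $T$ is breakable, and let $A$ and $B$ witness this.
Either $\Lambda=2^L$, or $T$ is enclosed at $2\Lambda$ by Lemma~\ref{lem:dichotomy}.
Since $\kappa_\Lambda\le\kappa_{2\Lambda}$ and $w_\Lambda\le2w_{2\Lambda}$, in both cases there are $A_1\subseteq T$ and $U\subseteq V(P)$ with
\[
|A_1|\ge\tau-km=m,\qquad w_\Lambda(U)\le10k^5,\qquad\text{and}\qquad\kappa_\Lambda(A_1,V(P)\setminus U)\le3k^2.
\]

Apply Lemma~\ref{lem:level} with this set $U$, first to $(A_1,V(P)\setminus U)$ and then to $(A,B)$.
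As $9k^2+10k^5\le K$, we obtain $R_1,R_2\in\mathcal R_0$ such that
\begin{align*}
R_1\cap V(P)&\subseteq U,&|A_1\setminus R_1|+|E_U\cap\partial R_1|&\le K,\\
R_2\cap B&=\emptyset,&|A\setminus R_2|+|E_U\cap\partial R_2|&\le K.
\end{align*}
Every edge of $P$ with an endpoint in $R_1$ belongs to $E_U$.
Hence, $|\partial R_1|\le K$ and $|\partial(R_1\cap R_2)|\le2K$.

If $|T\setminus R_1|>2K$, then we take $R=R_1$, which contains at least $m-K>2K$ vertices of $T$.
Otherwise, we take $R=R_1\cap R_2$.
This set contains at least $m-2K-K>2K$ vertices of $A$, and it avoids the at least $m$ vertices of $B$.
\end{proof}

\section{Reduction, regions, and the algorithm}\label{sec:algorithm}

We begin by deducing Theorem~\ref{thm:main} from Theorem~\ref{thm:main2}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $q=1$, the path problem is the ordinary shortest path problem.
For $q\ge2$, apply Theorem~\ref{thm:main2} with $r=q-1$, $\Gamma_i=\mathbb Z/q\mathbb Z$, $\gamma_i(e)=1$ for every edge $e$, and $g_i=p+i$.
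The feasible paths are exactly the $(s,t)$-paths of length congruent to $p$ modulo $q$.

For cycles, consider each edge $uv$, find a lightest $(u,v)$-path of length congruent to $p-1$ in $G-uv$, and close it with $uv$. Return the lightest cycle obtained, if there is one.
\end{proof}

It remains to prove Theorem~\ref{thm:main2}.
Let $\mathcal R$ be the family from Proposition~\ref{prop:cut}, enlarged by adding all one-vertex sets and then all complements in $V(G)$.
Let $c=\tau+2$.

\subsection{Regions}

A \emph{region} is an intersection of at most $c$ members of $\mathcal R$, where the empty intersection is $V(G)$.
There are polynomially many regions.

Let $X\subseteq V(P)$.
A set $D\subseteq E(P)$ \emph{describes} $X$ if every component of $P-D$ either lies in $X$, or is disjoint from some member of $\mathcal R$ that contains $X$.
We call $X$ \emph{simple} if it is nonempty and is described by a set of at most $\tau+1$ edges.
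For example, $V(P)$ is described by the empty set.
If $X$ is simple, then $P[X]$ has at most $c$ components. Choosing one member of $\mathcal R$ for each component of $P-D$ outside $X$ gives a region $Y$ with $Y\cap V(P)=X$.

The next lemma follows the usual construction of a tree-decomposition from balanced separators~\cite{RS13}.

\begin{lemma}\label{lem:split}
Every simple set $X$ with $|X|\ge2$ can be partitioned into two simple sets.
\end{lemma}
\begin{proof}
Let $D$ be a smallest set describing $X$.
For $R\in\mathcal R$, let $D_R$ consist of $\partial R$ and the edges of $D$ with both endpoints in $R$.
A component of $P-D_R$ is either disjoint from $R$, or contained both in $R$ and in a component of $P-D$.
It follows that $D_R$ describes $X\cap R$.

If $|D|<\tau$, then choose $v\in X$, and use $R=\{v\}$ and its complement.
Both $\{v\}$ and $X\setminus\{v\}$ are described by at most $|D|+2\le\tau+1$ edges.

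Otherwise, choose $\tau$ edges of $D$, and let $T$ be the set of their first endpoints along $P$.
Let $R$ be given by Proposition~\ref{prop:cut}.
More than $2K$ edges of $D$ have an endpoint outside $R$, while $|\partial R|\le2K$. So $|D_R|<|D|$.
The same holds for the complement of $R$.
Thus, both $X\cap R$ and $X\setminus R$ are described by fewer than $|D|$ edges.
By the choice of $D$, neither equals $X$. Hence, both are nonempty and simple.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}

The \emph{pattern} of a linear forest is the set that contains, for each component, the set of its one or two endpoints.
Distinct linear forests with the same pattern have distinct edge sets, and hence distinct weights.

For a fixed finite group, it would suffice to keep the lightest forest for each region, pattern, and label.
For arbitrary groups, we keep a bounded number of representatives, using the standard rank argument for skew set pairs; compare~\cite{Frankl}.
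Let $\ast$ be a symbol outside all the groups.
A forest $F$ \emph{avoids} a vector $z\in\prod_{i\in[r]}(\Gamma_i\cup\{\ast\})$ if $\gamma_i(F)\ne z_i$ for all $i$.
In a list $\mathcal F$ of distinct linear forests with a common pattern, a member is \emph{essential} if, for some $z$, it is the lightest member avoiding $z$.

\begin{lemma}\label{lem:essential}
Such a list $\mathcal F$ has at most $2^r$ essential members, and they can be found in polynomial time.
\end{lemma}
\begin{proof}
To find them, it suffices to try the at most $(|\mathcal F|+1)^r$ vectors $z$ in which each $z_i$ is either $\ast$ or $\gamma_i(F)$ for some $F\in\mathcal F$.

Let $F_1,\ldots,F_\ell$ be the essential members in order of increasing weight, with corresponding vectors $z^1,\ldots,z^\ell$.
Let $\varphi$ assign distinct real numbers to the finitely many values involved, and put
\[
M_{ab}=\prod_{i\in[r]}\bigl(\varphi(\gamma_i(F_a))-\varphi(z^b_i)\bigr)\qquad\text{for }a,b\in[\ell].
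\]
Then $M_{bb}\ne0$, and $M_{ab}=0$ for $a<b$. So $M$ has rank $\ell$.
Expanding the product writes $M$ as a sum of $2^r$ matrices of rank at most $1$. Hence, $\ell\le2^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
For every region $Y$ and every set $\sigma$ of at most $c$ vertex sets of size one or two, the algorithm maintains a list $\mathcal F(Y,\sigma)$ of distinct linear forests in $G[Y]$ with pattern $\sigma$.
Initially, $\mathcal F(Y,\{\{v\}\})$ contains the one-vertex forest $v$ for each $v\in Y$, and all other lists are empty.
The algorithm performs the following round $|V(G)|$ times.
\begin{enumerate}[label=(\arabic*)]
\item Consider every two disjoint forests $F_1$ and $F_2$ stored at the start of the round, and every set of edges of $G$ between endpoints of components of $F_1$ and endpoints of components of $F_2$.
Let $F$ be obtained from $F_1\cup F_2$ by adding these edges.
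If $F$ is a linear forest with at most $c$ components, with pattern $\sigma$, then add it to $\mathcal F(Y,\sigma)$ for every region $Y\supseteq V(F)$.
\item Replace each list by its essential members.
\end{enumerate}
At the end, the algorithm returns the lightest feasible path in $\mathcal F(V(G),\{\{s,t\}\})$. If this list has no feasible path, then it reports that none exists.

There are polynomially many lists, and by Lemma~\ref{lem:essential}, each has at most $2^r$ members at the start of a round.
For each pair $F_1,F_2$, there are at most $2^{4c^2}$ edge sets to consider.
Thus, the algorithm runs in polynomial time.
It returns only feasible paths, so it is correct when there is none. We now assume that $P$ exists.

\begin{claim}\label{cl:stays}
Let $X$ be simple, let $Y$ be a region with $Y\cap V(P)=X$, and let $\sigma$ be the pattern of $P[X]$.
Once $P[X]$ is in $\mathcal F(Y,\sigma)$, it is never removed.
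\end{claim}
\begin{clproof}
Let $z_i=g_i-\gamma_i(E(P)\setminus E(P[X]))$ for $i\in[r]$.
As $P$ is feasible, $P[X]$ avoids $z$.
Let $F$ be any linear forest in $G[Y]$ with pattern $\sigma$ that avoids $z$.
Replace each component of $P[X]$ in $P$ by the component of $F$ with the same endpoints.
Since $F$ is disjoint from $V(P)\setminus X$, the result is an $(s,t)$-path, and it is feasible by the choice of $z$.
So $w(F)\ge w(P[X])$.
Therefore, $P[X]$ is essential whenever it is in the list.
\end{clproof}

We show by induction on $|X|$ that, for all $X$, $Y$, and $\sigma$ as in Claim~\ref{cl:stays}, the forest $P[X]$ is in $\mathcal F(Y,\sigma)$ after $|X|-1$ rounds.
For $|X|=1$, this holds by the initialization.
Otherwise, Lemma~\ref{lem:split} partitions $X$ into simple sets $X_1$ and $X_2$.
By induction and Claim~\ref{cl:stays}, both $P[X_1]$ and $P[X_2]$ are stored after $|X|-2$ rounds.
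Every edge of $P$ between $X_1$ and $X_2$ joins endpoints of components of these two forests.
Hence, the next round adds $P[X]$ to $\mathcal F(Y,\sigma)$, where it stays.

Taking $X=V(P)$ and $Y=V(G)$, we conclude that the algorithm returns $P$.
\end{proof}

\subsection{Corollary on regular path queries}

Let $\Sigma$ be a finite alphabet. If every edge of $G$ carries a letter of $\Sigma$, then each $(s,t)$-path \emph{spells} a word.
Martens and Popp~\cite{MP} studied for which regular languages one can efficiently decide whether some path in an undirected graph spells a word of the language.
A language is \emph{commutative} if it is closed under permuting the letters of a word.

\begin{corollary}\label{cor:regular}
Let $\mathcal L\subseteq\Sigma^*$ be a fixed commutative regular language.
Given a graph whose edges carry letters of $\Sigma$ and nonnegative integer weights, and distinct vertices $s$ and $t$, one can find in polynomial time a minimum-weight $(s,t)$-path spelling a word of $\mathcal L$, or report that there is none.
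\end{corollary}
\begin{proof}
Fix a deterministic finite automaton for $\mathcal L$.
There are positive integers $\theta$ and $q$ such that, for every letter $a$, the words $a^\theta$ and $a^{\theta+q}$ act in the same way on its states.
As $\mathcal L$ is commutative, membership depends only on the number $n_a$ of occurrences of each letter $a$. It does not change when $q$ is added to some $n_a\ge\theta$.
Thus, $\mathcal L$ is a finite union of languages, each given by one condition for each letter $a$, of the form
\[
n_a=j\quad(\text{with }j<\theta),\qquad\text{or}\qquad n_a\ge\theta\ \text{ and }\ n_a\equiv p\pmod q.
\]
We treat these languages separately.

Observe that $n_a$ is the sum of the labelling that is $1$ on the edges with letter $a$ and $0$ elsewhere.
A condition of the second form forbids $\theta$ values of this sum in $\mathbb Z$ and $q-1$ values in $\mathbb Z/q\mathbb Z$.
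For a condition of the first form, we try every set of $j$ edges with letter $a$, delete the other edges with this letter, and forbid the nonnegative values smaller than $j$ in $\mathbb Z$.
This gives polynomially many instances, each with a bounded number of constraints.
We solve them by Theorem~\ref{thm:main2} and return the lightest path found.
\end{proof}

\end{document}
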